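\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{problem}[equation]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fT}{\mathfrak T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\en}{\mathsf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Two weight inequalities with no doubling measure]{A characterization of two weight $L^p$ inequalities for smooth singular integrals and their maximal truncations, with no doubling measure}
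\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a singular integral on $\R^n$ with a smooth Calder\'on--Zygmund kernel, let $1<p<\infty$, and let $\sigma,\omega$ be any measures satisfying the classical two weight $A_p$ condition. We prove that $T$ maps $L^p(\sigma)$ to $L^p(\omega)$ if and only if
\[
\int_Q|T(\chi_E\sigma)|^p\,d\omega\le C\int_Qd\sigma,\qquad
\int_Q|T^*(\chi_E\omega)|^{p'}d\sigma\le C\int_Qd\omega
\]
for all cubes $Q$ and sets $E\subset Q$. A condition whose exponent is at least $2$ is needed only for $E=Q$. In particular, $T$ is of strong type exactly when $T$ and $T^*$ are of weak type. The maximal truncation $T_\flat$ is characterized in the same way, with $T_\flat$ replacing $T$ in the first condition only. No doubling, energy, maximal function, ellipticity or vector-valued hypothesis is made. For smooth kernels this removes the side conditions from a theorem of Lacey, Sawyer and Uriarte-Tuero, and determines the range of $p$ in which their testing condition can be simplified.
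\end{abstract}
\maketitle

\section{Introduction}

Sawyer's two weight theorems for the maximal function and for fractional integrals \cite{Saw1,Saw2,Saw3} reduce a norm inequality to scalar tests on cubes. For fractional integrals they also show that the strong type inequality is the conjunction of two weak type inequalities. Lacey, Sawyer and Uriarte-Tuero \cite{LSU} sought such a theory for singular integrals, for all $1<p<\infty$, and characterized the weak type of maximal truncations. Their strong type theorem assumes that $\sigma$ is doubling and, for general kernels, that the maximal function satisfies the two weight inequality in both directions. Its forward testing condition involves all subsets of a cube, and they asked whether this can be simplified. A dyadic model is treated in \cite{LSU2}.

Since then the Hilbert transform has been characterized for $p=2$ in \cite{LSSU,Lac,Hyt}, following the program of Nazarov, Treil and Volberg \cite{NTV3}. Those proofs use energy conditions, which are not necessary in higher dimensions \cite{Saw4}. The $L^2$ theorems in $\R^n$ either assume them \cite{SSU} or restrict the measures, for instance by placing one of them on a curve \cite{SSU2,LSSW}. When $p\ne2$, testing on indicators of cubes is insufficient even for the Hilbert transform \cite{ALSU}. Hyt\"onen and Vuorinen \cite{HV} proposed $\ell^2$-valued, or quadratic, conditions instead. Sawyer and Wick proved these sufficient for vector Riesz transforms when both measures are doubling \cite{SW1}, and for the Hilbert transform under a side condition when $4/3<p<4$ \cite{SW2}.

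We show that the scalar conditions of \cite{LSU} suffice in every dimension, for every $p$, and for arbitrary measures. The main example is the vector Riesz transform $\mathbf R$, with maximal truncation $\mathbf R_\flat$. Suppose that $\sigma$ and $\omega$ share no point mass, and let $p\ge2$.
\begin{itemize}
\item $\mathbf R$, and also $\mathbf R_\flat$, maps $L^p(\sigma)$ to $L^{p,\infty}(\omega)$ if and only if the $A_p$ condition holds and $\int_Q|\mathbf R(\chi_E\omega)|^{p'}d\sigma\le C\int_Qd\omega$ for all cubes $Q$ and all $E\subset Q$.
\item $\mathbf R$ maps $L^p(\sigma)$ to $L^p(\omega)$ if and only if in addition $\int_Q|\mathbf R(\chi_Q\sigma)|^pd\omega\le C\int_Qd\sigma$ for all cubes $Q$.
\item The preceding statement remains true with $\mathbf R_\flat$ in place of $\mathbf R$.
\end{itemize}
For $p<2$ the same holds with the forward test applied to all $\chi_E$, $E\subset Q$.

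\subsection{Two Weight Inequalities for Singular Integrals}
Throughout, $\sigma$ and $\omega$ are locally finite positive Borel measures on $\R^n$ and $1<p<\infty$. Cubes are half-open with sides parallel to the axes, $\ell(Q)$ is the side length, and $|Q|_\sigma=\sigma(Q)$. A \emph{smooth kernel of order $d>0$} is a function $K$, defined off the diagonal with values in $\mathbb C^N$, such that
\begin{equation}\label{kernel}
|\partial_x^\alpha K(x,y)|+|\partial_y^\alpha K(x,y)|\le C_\alpha|x-y|^{-d-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
The classical case is $d=n$. We call $K$ \emph{elliptic} if $|K(x,y)|\ge c|x-y|^{-d}$. The Hilbert, Cauchy and Beurling kernels and the vector Riesz kernels of all orders are elliptic. The kernel of a single Riesz transform on $\R^n$, $n\ge2$, is smooth but not elliptic.

Fix a smooth nondecreasing $\zeta$ that vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty]$, and put $\zeta_\varepsilon(x,y)=\zeta(|x-y|/\varepsilon)$. For $0<\varepsilon<R$ let $T_{\varepsilon,R}$ have kernel $(\zeta_\varepsilon-\zeta_{2R})K$, and set
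\[
T_\flat(f\sigma)=\sup_{0<\varepsilon<R}|T_{\varepsilon,R}(f\sigma)| .
\]
An inequality for $T$ means that inequality for all $T_{\varepsilon,R}$ with one constant. The operator $T^*$ has kernel $K(y,x)$. Norms are computed on bounded $f$ of compact support. The $A_p$ constant is
\[
\fA=\sup_Q\ \ell(Q)^{-d}|Q|_\omega^{1/p}|Q|_\sigma^{1/p'} .
\]
Let $\fT$ and $\fT_*$ be the best constants in
\begin{align}
\int_Q|T(\chi_E\sigma)|^p\,d\omega&\le\fT^p\,|Q|_\sigma,\label{fwd}\\
\int_Q|T^*(\chi_E\omega)|^{p'}d\sigma&\le\fT_*^{p'}|Q|_\omega,\label{dual}
\end{align}
over all cubes $Q$ and Borel sets $E\subset Q$. Let $\fT_\flat$ be the best constant in \eqref{fwd} with $T_\flat$ in place of $T$. We write $\fT^\circ,\fT_*^\circ,\fT_\flat^\circ$ when only $E=Q$ is tested. Each testing constant is at most the norm of the corresponding operator. By duality, $\fT_*$ is even bounded by a multiple of the weak type norm of $T$.

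\begin{theorem}[Weak-type inequalities]\label{thmW}
For every smooth kernel,
\[
\|T_\flat(f\sigma)\|_{L^{p,\infty}(\omega)}\le C(\fA+\fT_*)\|f\|_{L^p(\sigma)} .
\]
\end{theorem}

This strengthens the weak type theorem of \cite{LSU}, whose hypothesis is the analogue of \eqref{dual} for all linearizations of $T_\flat$. Our main results are the next two theorems.

\begin{theorem}[Strong-type inequalities]\label{thmS}
For every smooth kernel,
\begin{equation}\label{main}
\|T\|_{L^p(\sigma)\to L^p(\omega)}\le C\fA+C
\begin{cases}
\fT^\circ+\fT_*,&2<p<\infty,\\
\fT^\circ+\fT_*^\circ,&p=2,\\
\fT+\fT_*^\circ,&1<p<2 .
\end{cases}
\end{equation}
Hence, when $\fA<\infty$, $T$ is of strong type if and only if $T:L^p(\sigma)\to L^{p,\infty}(\omega)$ and $T^*:L^{p'}(\omega)\to L^{p',\infty}(\sigma)$ are bounded.
\end{theorem}

\begin{theorem}[Maximal singular integrals]\label{thmM}
\leavevmode
\begin{enumerate}
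\item For every smooth kernel, \eqref{main} holds with $T_\flat,\fT_\flat,\fT_\flat^\circ$ in place of $T,\fT,\fT^\circ$. The dual testing constants remain those of the linear operator.
\item If $K$ is elliptic and $\sigma,\omega$ share no point mass, then $\fA$ is bounded by a multiple of the weak type norm of $T$. In this case the two sides of \eqref{main}, and of its analogue for $T_\flat$, are comparable.
\item For each $1<p<2$ there are a smooth kernel with $n=d=1$ and measures such that $\fA+\fT_\flat^\circ<\infty$ and $T_\flat$ is of weak type, but $T$ is not of strong type.
\end{enumerate}
\end{theorem}

The constants depend only on $n,N,d,p,\zeta$ and finitely many $C_\alpha$, and in part (2) also on the ellipticity constant. Parts (1) and (3) answer the question of \cite{LSU} about the forward condition for the class of smooth kernels: the sets $E$ can be replaced by $Q$ exactly when $p\ge2$. Part (3) and its dual also show that the three cases of \eqref{main} cannot be merged. The middle case is the conjecture stated in \cite{LSU}, for $p=2$ and smooth kernels. Note that $\fA<\infty$ excludes common point masses, so our results do not contain the theorem of \cite{Hyt}.

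\begin{problem}
The kernels in \cite{LSU} are only Dini continuous, whereas our proof uses a number of derivatives depending on $d$ and $p$. How many are needed when $p\ne2$? Can the kernel in Theorem \ref{thmM}(3) be the Hilbert kernel?
\end{problem}

\section{Overview of the Proofs, General Principles}

The hard part of a two weight inequality is the interaction of a large cube $L$ with cubes $J$ deep inside it. Pivotal and energy conditions control this interaction by taking absolute values of the contribution of $L^c$. We keep that contribution and replace it by a Taylor polynomial of high degree. The remainder is controlled by $A_p$. (Higher moments were used in two weight theory in \cite{RSW}.)

The polynomial may have large coefficients and still be small in $L^p(\omega)$, because $\omega$ may concentrate near its zero set. We show that while this happens one can work modulo that polynomial, and we induct on the dimension of the space of polynomials. This is Lemma \ref{tree}, the main new ingredient. It holds for all exponents and uses no orthogonality. Maximal truncations are then treated as linear operators in one more dimension.

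\subsection{Reductions}
We abbreviate $T(f\sigma)$ and $T^*(g\omega)$ to $Tf$ and $T^*g$. Taking components and real and imaginary parts, we assume that $K$ and all functions are real. A bound in \eqref{fwd} or \eqref{dual} extends, with twice the constant, from $\chi_E$ to all functions on $Q$ bounded by $1$.

Call a smooth kernel \emph{truncated} if it vanishes when $|x-y|$ is small and when it is large. It suffices to prove our estimates for a single truncated kernel, with constants as described above. For $T_\flat$, note that $T_{\varepsilon,R}=T_{\varepsilon,R_1}-T_{2R,R_1}$ when $2R<R_1$. Also, for $\varepsilon_0\le\varepsilon<R_1$, the kernel of $T_{\varepsilon,R_1}$ is $\zeta_\varepsilon$ times the kernel of $T_{\varepsilon_0/2,R_1}$. So it is enough to bound $\sup_{\varepsilon_0\le\varepsilon<R_1}|T_\varepsilon f|$, where $T_\varepsilon$ has kernel $\zeta_\varepsilon K$ and $K$ is truncated.

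Multiplying $\omega$ by a constant, we always assume that the sum of the constants in the hypothesis is at most $1$. Then H\"older's inequality on cubes of side $\varrho$ shows that
\begin{equation}\label{single}
\mathsf A_\varrho f(x)=\varrho^{-d}\int_{|x-y|\le\varrho}|f|\,d\sigma\quad\text{satisfies}\quad\|\mathsf A_\varrho f\|_{L^p(\omega)}\lesssim\|f\|_{L^p(\sigma)} .
\end{equation}
In particular, an operator with truncated kernel has finite norm.

\subsection{Martingales and Good Cubes}
Given a dyadic grid and a measure, let $\langle f\rangle_L$ be the average of $f$ on $L$. A null cube inherits the average of its parent. Put $\Delta_If=\sum_L(\langle f\rangle_L-\langle f\rangle_I)\chi_L$, summed over the children $L$ of $I$. We use the inequalities of Doob and Burkholder \cite{Bur}, which hold for every measure. They imply that for disjoint families $\mathcal C_i$ of cubes,
\begin{equation}\label{cotype}
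\sum_i\Big\|\sum_{I\in\mathcal C_i}\Delta_If\Big\|_t^t\lesssim\|f\|_t^t,\qquad 2\le t<\infty .
\end{equation}

Fix an integer $\kappa\ge1$ so large that
\begin{equation}\label{gamma}
\gamma=\kappa+d+\tfrac12\quad\text{satisfies}\quad\gamma(t-1)\ge dt+1\quad\text{for }t=p,p' .
\end{equation}
Put $\vartheta=1/(4\gamma+1)$. Then $\gamma\vartheta/(1-\vartheta)=\frac14$ and $\vartheta(d+1)\le\frac14$.

Let $\cD,\cD'$ be independent random dyadic grids as in \cite{NTV2}. Thus the cubes of side $2^k$ are those of the standard grid translated by $\sum_{i<k}2^i\xi_i$, with $\xi_i$ independent and uniform in $\{0,1\}^n$. We use $\cD$ with $\sigma$ and $\cD'$ with $\omega$. A cube $J$ of either grid is \emph{good} if
\[
\dist(J,\partial L)\ge\ell(J)^\vartheta\ell(L)^{1-\vartheta}
\]
for every $L$ in the other grid with $\ell(L)\ge2^r\ell(J)$. For such $J$ and $L$, either $J\cap L=\emptyset$ or $J\subset L$. In the second case we write $J\Subset L$.

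With its own grid fixed, a cube is bad with probability at most $\mathbf p=C2^{-\vartheta r}$. For numbers $x_I$ we have
\[
\mathbb E\Big(\sum_{I\text{ bad}}x_I^2\Big)^{t/2}\le\mathbf p^{\min(1,t/2)}\Big(\sum_Ix_I^2\Big)^{t/2},
\]
by Jensen's inequality if $t\le2$, and by factoring out $(\sum_Ix_I^2)^{t/2-1}$ if $t>2$. Hence
\begin{equation}\label{bad}
\mathbb E\Big\|\sum_{I\text{ bad}}\Delta_If\Big\|_t^t\lesssim\mathbf p^{\min(1,t/2)}\|f\|_t^t .
\end{equation}

\begin{lemma}\label{sep}
Let $\phi_A$ be supported in $A\in\cD$. Let $\psi_B$ be supported in a good cube $B\in\cD'$ and have $\omega$-mean zero. Then
\[
\sum_{\substack{A\cap B=\emptyset\\ \ell(A)\ge2^r\ell(B)}}|\langle T\phi_A,\psi_B\rangle_\omega|\lesssim\Big(\sum_A\|\phi_A\|_{L^p(\sigma)}^p\Big)^{1/p}\Big(\sum_B\|\psi_B\|_{L^{p'}(\omega)}^{p'}\Big)^{1/p'} .
\]
The same holds for $T^*$, with the measures, grids and exponents interchanged.
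\end{lemma}

\begin{proof}
Let $\ell(A)=2^k=2^m\ell(B)$. By cancellation we may replace $K$ by $\ell(B)|x-y|^{-d-1}$ and take absolute values. Goodness gives $|x-y|\ge2^{k-\vartheta m}$ on $B\times A$. So this kernel is dominated by that of $\sum_{i\ge-\vartheta m}2^{-m-i}\mathsf A_{2^{k+i}}$. For fixed $m$ and $i$, apply \eqref{single} and then H\"older's inequality in $k$. Finally, $\sum_m\sum_{i\ge-\vartheta m}2^{-m-i}<\infty$.
\end{proof}

\section{The proof of Theorem \ref{thmW}: Weak-type Inequalities}

We combine the good-$\lambda$ argument of \cite{LSU} with a Cotlar inequality, which we prove by passing to doubling cubes as in \cite{NTV1}. In this section $K$ is truncated and $T_\flat f=\sup_\varepsilon|T_\varepsilon f|$. By duality, \eqref{dual} gives
\begin{equation}\label{L1test}
\int_Q|T(\chi_Qf)|\,d\omega\lesssim\|\chi_Qf\|_{L^p(\sigma)}|Q|_\omega^{1/p'} .
\end{equation}
For $x\in\operatorname{supp}\omega$ let $Q_\varrho$ be the cube with center $x$ and side $\varrho$, and put
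\[
M_\omega h(x)=\sup_\varrho\frac1{|Q_\varrho|_\omega}\int_{Q_\varrho}|h|\,d\omega,\qquad
M_pf(x)=\sup_\varrho\Big(\frac1{|Q_\varrho|_\omega}\int_{Q_\varrho}|f|^pd\sigma\Big)^{1/p}.
\]
By Besicovitch's covering theorem, $M_\omega$ maps $L^1(\omega)$ to $L^{1,\infty}(\omega)$ and $M_p$ maps $L^p(\sigma)$ to $L^{p,\infty}(\omega)$. H\"older's inequality gives
\begin{equation}\label{Mp}
\varrho^{-d}\int_{Q_\varrho}|f|\,d\sigma\le a(\varrho)M_pf(x),\qquad a(\varrho)=\varrho^{-d}|Q_\varrho|_\sigma^{1/p'}|Q_\varrho|_\omega^{1/p}\le1 .
\end{equation}

\begin{lemma}\label{cotlar}
If $f$ is supported in $3Q$ and $x\in Q\cap\operatorname{supp}\omega$, then
\[
T_\flat f(x)\le M_\omega(\chi_{5Q}Tf)(x)+CM_pf(x).
\]
\end{lemma}

\begin{proof}
Given $\varepsilon$, let $\varrho=2^j\varepsilon$, where $j\ge0$ is least with $|Q_{2\varrho}|_\omega\le2^{p(d+1)}|Q_\varrho|_\omega$. Then $a(2^i\varepsilon)\le2^{i-j}$ for $0\le i\le j$. The same computation shows that $j$ exists unless $\sigma=0$. Put $f'=f\chi_{Q_{2\varrho}^c}$. Summing \eqref{Mp} over the intermediate scales gives $|T_\varepsilon f(x)-Tf'(x)|\lesssim M_pf(x)$.

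If $\varrho\ge4\ell(Q)$ then $f'=0$ and we are done. Otherwise $Q_\varrho\subset5Q$. By \eqref{kernel} and \eqref{Mp}, the oscillation of $Tf'$ on $Q_\varrho$ is at most $CM_pf(x)$. Now average $|Tf'|\le|Tf|+|T(f\chi_{Q_{2\varrho}})|$ over $Q_\varrho$. By \eqref{L1test} on $Q_{2\varrho}$ and the choice of $\varrho$, the last term contributes at most $CM_pf(x)$.
\end{proof}

The set $\Omega_\lambda=\{T_\flat f>\lambda\}$ is open, and $W=\sup_\lambda\lambda^p|\Omega_\lambda|_\omega$ is finite because $T_\flat f$ is bounded with compact support. Cover $\Omega_\lambda$ by Whitney cubes $Q$ such that $\sum\chi_{5Q}\le C\chi_{\Omega_\lambda}$ and each $CQ$ contains a point $z\notin\Omega_\lambda$.

Let $x\in Q\cap\operatorname{supp}\omega$ and $\varepsilon'=\max(\varepsilon,\ell(Q))$. Then $T_\varepsilon(\chi_{(3Q)^c}f)(x)=T_{\varepsilon'}(\chi_{(3Q)^c}f)(x)$. By \eqref{kernel} and \eqref{Mp}, this differs from $T_{\varepsilon'}f(z)$ by at most $CM_pf(x)$. We obtain the maximum principle $T_\flat(\chi_{(3Q)^c}f)(x)\le\lambda+CM_pf(x)$. For small $c$, Lemma \ref{cotlar} and \eqref{L1test} now give
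\begin{align*}
|Q\cap\Omega_{2\lambda}\cap\{M_pf\le c\lambda\}|_\omega&\lesssim\lambda^{-1}\int_{5Q}|T(\chi_{3Q}f)|\,d\omega\\
&\lesssim\lambda^{-1}\|\chi_{3Q}f\|_{L^p(\sigma)}|5Q|_\omega^{1/p'} .
\end{align*}
Summing over $Q$ yields $W\lesssim\|f\|_{L^p(\sigma)}W^{1/p'}+\|f\|_{L^p(\sigma)}^p$. This proves Theorem \ref{thmW}.

\section{Polynomials on Trees}

In this section $1<t<\infty$ is arbitrary and no operator appears.

\subsection{Trees and Variation}
A \emph{tree} is a finite family $\cT$ of cubes from one grid with a largest member. Children and the parent $\widehat L$ are taken within $\cT$, so a child may be much smaller than its parent. A \emph{subtree} is a subfamily $\cR$ with a largest member $F(\cR)$, its \emph{top}, which contains every cube of $\cT$ lying between two of its members. Let $\cR^+$ consist of the members of $\cR$ and their children.

Fix real numbers $c_L$, $L\in\cT$, and put $\delta_L=c_L-c_{\widehat L}$. For $\cS\subset\cT$ define
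\[
V(\cS)=\sup\sum_{\cR}\int\sup_{L\in\cR^+}|c_L-c_{F(\cR)}|^t\chi_L\,d\sigma,
\]
where the first supremum is over all collections of disjoint subtrees $\cR\subset\cS$. The function $V$ is monotone, and superadditive on disjoint families. Taking subtrees with one member shows that $\sum_{\widehat L\in\cS}|\delta_L|^t|L|_\sigma\le V(\cS)$. We will use two upper bounds:
\begin{align}
V(\cT)&\le\Big\|\sum_L|\delta_L|\chi_L\Big\|_{L^t(\sigma)}^t,\label{VBV}\\
V(\cT)&\lesssim\|f\|_{L^t(\sigma)}^t\qquad\text{if }t\ge2\text{ and }c_L=\langle f\rangle_L .\label{Vmart}
\end{align}
The first holds because disjoint subtrees involve distinct increments $\delta_L$. The second, which we need when $\cT$ consists of all dyadic subcubes of a cube down to some scale, follows from Doob's inequality and \eqref{cotype}.

Let $Y$ be a finite set of cubes from a second grid. A \emph{vector} is a family $x=(x_J)_{J\in Y}$ of functions, with $x_J$ vanishing off $J$. Its norm is
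\[
\|x\|=\Big\|\Big(\sum_J|x_J|^s\Big)^{1/s}\Big\|_{L^t(\omega)},\qquad s=\max(t,2),
\]
and $\|\cdot\|_*$ is the dual norm. Vectors indexed by a subset of $Y$ are extended by zero. Since $s\ge t$, every partition $Y=\bigcup Y^i$ satisfies
\begin{equation}\label{lattice}
\|x\|^t\le\sum_i\|x|_{Y^i}\|^t,\qquad\sum_i\|y|_{Y^i}\|_*^{t'}\le\|y\|_*^{t'} .
\end{equation}
Equality holds if cubes from different classes are disjoint.

Suppose that each $J\in Y$ is \emph{attached} to a cube $N(J)\supset J$ of a tree, and put $Y_L=\{J:N(J)\subset L\}$. Let $h_L$ be numbers, and let $\|x|_{Y_L}\|^t\le|L|_\sigma$ whenever $h_L\ne0$. Then
\begin{equation}\label{para}
\|(h_{N(J)}x_J)_J\|^t\lesssim\int\sup_L|h_L|^t\chi_L\,d\sigma .
\end{equation}
To see this, partition $Y$ according to $2^k<|h_{N(J)}|\le2^{k+1}$, use \eqref{lattice}, and apply the hypothesis to the maximal $L$ with $|h_L|>2^k$. This is the usual proof of the Carleson embedding theorem, which we also use in its scalar form.

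\subsection{Projections}
Let $\cP$ be the space of real polynomials of degree at most $\kappa$, modulo constants, with the norms $[q]_L=\sup_L|\nabla q|$.

\begin{lemma}\label{proj}
There are $C_0,N_0$, depending only on $n$ and $\kappa$, with the following property. Let $\cK\subset\cP$ be a subspace. Every subtree splits into subtrees $\cQ$, whose tops have overlap at most $N_0$, such that each $L\in\cQ$ admits a projection $\Pi_L$ of $\cP$ onto $\cK$ with
\[
[\Pi_Lq]_M\le C_0[q]_M\qquad\text{for all }q\in\cP\text{ and }L\subset M\in\cQ .
\]
\end{lemma}

\begin{proof}
Consider first a chain of cubes with a common point $x$. For $M$ in the chain, $[q]_M$ is comparable to $\max_{1\le|\alpha|\le\kappa}\ell(M)^{|\alpha|-1}|\partial^\alpha q(x)|$. Let $q_1,\dots,q_m$ be a basis of $\cK$. To each set $A$ of $m$ such multi-indices associate the quantity
\[
\big|\det\big(\ell^{|\alpha|-1}\partial^\alpha q_i(x)\big)_{\alpha\in A,\ i\le m}\big| ,
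\]
which is a monomial in $\ell$. The set of $\ell>0$ at which a given $A$ maximizes it is an interval. For such an $A$ define $\Pi q\in\cK$ by $\partial^\alpha(\Pi q-q)(x)=0$ for $\alpha\in A$. By Cramer's rule, $[\Pi q]_M\le C_0[q]_M$ whenever $\ell(M)$ is in that interval. Thus every chain is covered by at most $N_0$ blocks of consecutive cubes, each block having a common projection of norm at most $C_0$.

Now start from the top $H$ of the given subtree. Let $\cQ$ consist of those $L$ for which one projection has norm at most $C_0$ for all $M$ with $L\subset M\subset H$. Repeat with the maximal remaining cubes as tops. Two successive tops in a chain cannot lie in the same block, so a chain contains at most $N_0$ tops.
\end{proof}

\subsection{The Main Lemma}
Let $\cS$ be a subtree with top $F_0$, and attach each $J\in Y$ to a cube $N(J)\in\cS$. Let $D_J$ be linear maps from $\cP$ to $L^t(J,\omega)$, and put $\iota_Lq=(D_Jq)_{J\in Y_L}$. Given a vector $\beta$ and polynomials $S_L\in\cP$, set
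\[
b_L=\beta|_{Y_L}-\iota_LS_L,\qquad Z(\cR)=\sum_{L\in\cR\setminus\{F(\cR)\}}\delta_Lb_L\quad\text{for subtrees }\cR\subset\cS .
\]

\begin{lemma}\label{tree}
Suppose that, for all $L\in\cS$, $J\in Y$ and $q\in\cP$,
\begin{align}
\|b_L\|^t&\le C_1|L|_\sigma,\label{H1}\\
\|D_Jq\|_{L^t(\omega)}&\le C_1|J|_\omega^{1/t}\ell(J)[q]_{N(J)} .\label{H2}
\end{align}
Suppose also that, whenever $L'\in\cS$ is a child of $L$ and $J\in Y_{L'}$,
\begin{equation}\label{H3}
|L|_\omega^{1/t}\ell(L)[S_{L'}-S_L]_L\le C_1|L|_\sigma^{1/t}\big(\ell(L)/\ell(J)\big)^{1/4} .
\end{equation}
Then $\|Z(\cS)\|^t\le CV(\cS)$, where $C$ depends only on $n,\kappa,t,C_1$.
\end{lemma}

\begin{proof}
We induct on the codimension of $\cK=\bigcap_J\ker D_J$, proving the statement for all $C_1$ at each stage. If $\cK=\cP$, then $Z(\cS)=((c_{N(J)}-c_{F_0})\beta_J)_J$, and \eqref{para} applies. Assume that $\cK\ne\cP$.

\smallskip
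\emph{Step 1: the energy of one polynomial.} Fix $q\notin\cK$, and let $[q]_M'$ be its distance to $\cK$ in the norm $[\cdot]_M$. Put $a=1/(2t)$ and
\[
\en_M=\|\iota_Mq\|^t,\qquad\Gamma_M=|M|_\omega\big(\ell(M)[q]'_M\big)^t,\qquad\rho_M=(\en_M/\Gamma_M)^a,
\]
with $0/0=0$. By \eqref{lattice} and \eqref{H2}, summing one generation of $J$ at a time,
\begin{equation}\label{energy}
\en_M\le\big\|\big((\ell(M)/\ell(J))^{1/2}D_Jq\big)_{J\in Y_M}\big\|^t\lesssim\Gamma_M .
\end{equation}
So $\rho_M\lesssim1$. Summing over the children $M'\in\cS$ of $M$, we have $\en_M':=\sum\en_{M'}\le\en_M$ and $\sum\Gamma_{M'}\le\frac12\Gamma_M$. H\"older's inequality and \eqref{energy} give
\[
\sum_{M'}\rho_{M'}\en_{M'}\ge2^a(\en'_M)^{1+a}\Gamma_M^{-a}\ge2^a\rho_M\en_M-C(\en_M-\en_M') .
\]
Sum this over the cubes $M\in\cS$ contained in $F$. The last term telescopes and $2^a>1$, so
\begin{equation}\label{bellman}
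\sum_{M\subset F}\rho_M\en_M\le C_2\en_F .
\end{equation}

\emph{Step 2: working modulo $q$.} We claim that for every subtree $\cR\subset\cS$,
\begin{equation}\label{region}
\sum_{M\in\cR}\rho_M\chi_M\lesssim1\quad\text{implies}\quad\|Z(\cR)\|^t\lesssim V(\cR).
\end{equation}
Apply Lemma \ref{proj} to $\cR$ and the subspace $\cK+\R q$. The vector $Z(\cR)$ is the sum of the $Z(\cQ)$ and of the terms $\delta_Hb_H$, where $H\ne F(\cR)$ runs over the tops of the $\cQ$. These vectors have boundedly overlapping supports, and $\sum\|\delta_Hb_H\|^t\lesssim V(\cR)$. So it suffices to prove $\|Z(\cQ)\|^t\lesssim V(\cQ)$ for one $\cQ$, with top $H$.

Reattach each $J\in Y_H$ to the smallest cube of $\cQ$ containing $N(J)$, and call this cube $N(J)$ again. This changes neither $Y_L$ nor $b_L$ for $L\in\cQ$, and it preserves \eqref{H2}. Define
\[
D_J'=D_J(1-\Pi_{N(J)}),\qquad\beta_J'=\beta_J-D_J\Pi_{N(J)}S_{N(J)},
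\]
and let $b_L'$ be formed from $D_J'$, $\beta'$ and the same $S_L$. The maps $D_J'$ vanish on $\cK+\R q$ and satisfy \eqref{H2} with a larger constant. Telescoping gives
\[
b_L-b_L'=\sum_{M\in\cQ,\ M\subset L}v_M,\qquad v_{M,J}=D_J\Pi_{N(J)}(S_{M'}-S_M).
\]
Here $M'\in\cQ$ is the child of $M$ containing $N(J)$, and $v_{M,J}=0$ if there is none.

Write $\Pi_{N(J)}(S_{M'}-S_M)=\lambda q+k$ with $k\in\cK$. Then $v_{M,J}=\lambda D_Jq$ and $|\lambda|[q]_M'\le C_0[S_{M'}-S_M]_M$. By \eqref{H3},
\[
|v_{M,J}|\lesssim\big(|M|_\sigma/\Gamma_M\big)^{1/t}\big(\ell(M)/\ell(J)\big)^{1/4}|D_Jq| .
\]
(If $\Gamma_M=0$ then $|M|_\omega=0$ and $v_M=0$.) The Cauchy--Schwarz inequality and \eqref{energy} now give
\[
\|v_M\|^t\lesssim|M|_\sigma(\en_M/\Gamma_M)^{1/2}=\rho_M^t|M|_\sigma .
\]
The vector $v_M$ is supported in $M$. So the hypothesis of \eqref{region} and H\"older's inequality at each point show, for any numbers $h_M$, that
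\[
\Big\|\sum_Mh_Mv_M\Big\|^t\lesssim\sum_M\rho_M^{1-t}|h_M|^t\|v_M\|^t\lesssim\sum_M\rho_M|h_M|^t|M|_\sigma\lesssim\int\sup_M|h_M|^t\chi_M\,d\sigma .
\]
Taking $h_M=1$ for $M\subset L$ and $h_M=0$ otherwise shows that $b_L'$ satisfies \eqref{H1} with a larger constant. The induction hypothesis therefore bounds the $t$-th power of the norm of $\sum_{L\ne H}\delta_Lb_L'$ by $CV(\cQ)$. Taking $h_M=c_M-c_H$ gives the same bound for $\sum_{L\ne H}\delta_L(b_L-b_L')$. This proves \eqref{region}.

\smallskip
\emph{Step 3: choosing the polynomials.} Fix $y$ with $\|y\|_*=1$. We must show that $|\langle Z(\cS),y\rangle|\lesssim V(\cS)^{1/t}$. Put
\[
\nu_L=\sup\{|\langle\iota_Lq,y\rangle|:q\in\cP,\ \|\iota_Lq\|\le1\}.
\]
We partition $\cS$ into subtrees $\cR_F$, starting with $F=F_0$. Given $F$, choose $q\notin\cK$ with $\|\iota_Fq\|=1$ and $\langle\iota_Fq,y\rangle=\nu_F$. (If $\iota_F=0$, take any $q\notin\cK$.) With $\rho_M$ computed for this $q$, let
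\[
\cR_F=\Big\{L\in\cS:L\subset F,\ \sum_{L\subsetneq M\subset F}\rho_M\le2^tC_2\Big\}.
\]
Call the maximal cubes $E\in\cS\setminus\cR_F$ inside $F$ the \emph{exits} of $F$, and repeat the construction with each exit as top. Let $\cF$ be the family of all tops. By \eqref{region},
\begin{equation}\label{regionF}
\|Z(\cR_F)\|^t\lesssim V(\cR_F).
\end{equation}
By \eqref{bellman}, the exits of $F$ satisfy
\[
2^tC_2\sum_E\en_E\le\sum_{M\subset F}\rho_M\en_M\le C_2\en_F .
\]
Let $y_F$ be the restriction of $y$ to those $J$ with $N(J)\in\cR_F$. Splitting $\langle\iota_Fq,y\rangle$ between $y_F$ and the exits gives
\[
\nu_F\le\|y_F\|_*+\sum_E\en_E^{1/t}\nu_E\le\|y_F\|_*+\frac12\Big(\sum_E\nu_E^{t'}\Big)^{1/t'} .
\]
Take the $\ell^{t'}$ norm over $F\in\cF$ and use \eqref{lattice}. We obtain
\begin{equation}\label{nu}
\Big(\sum_{F\in\cF}\nu_F^{t'}\Big)^{1/t'}\le2 .
\end{equation}

\emph{Step 4: summation.} Define $\cE\subset\cF$ by a stopping time. It contains $F_0$, and if it contains $F$, it also contains the maximal $E\in\cF$, $E\subsetneq F$, with $\|b_F|_{Y_E}\|^t>2C_1|E|_\sigma$. By \eqref{H1} these $E$ carry at most half of $|F|_\sigma$. Hence
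\begin{equation}\label{sparseE}
\sum_{E\in\cE,\ E\subset F}|E|_\sigma\le2|F|_\sigma,\qquad F\in\cF .
\end{equation}
For $F\in\cF$ let $\beta^F=b_{E}|_{Y_F}$, where $E$ is the smallest member of $\cE$ containing $F$. Then $\|\beta^F\|^t\le2C_1|F|_\sigma$, and $\beta^F-\beta|_{Y_F}\in\iota_F\cP$. With $E$ running over the exits of $F$, put
\[
W_F=Z(\cR_F)+\sum_E\big(\delta_Eb_E-(c_E-c_F)\beta^E\big),\qquad\xi_F=\beta^F-\sum_E\beta^E .
\]
Summation by parts gives
\[
Z(\cS)=\sum_{F\in\cF}W_F+\sum_{F\in\cF}(c_F-c_{F_0})\xi_F .
\]

By \eqref{regionF}, $\|W_F\|^t\lesssim V(\cR_F)$. On $Y_E$ the multiples of $\beta$ in $W_F$ cancel, so $W_F|_{Y_E}\in\iota_E\cP$. Therefore
\[
|\langle W_F,y\rangle|\le\|W_F\|\Big(\|y_F\|_*+\Big(\sum_E\nu_E^{t'}\Big)^{1/t'}\Big).
\]
By H\"older's inequality, \eqref{lattice} and \eqref{nu}, these terms sum to at most $CV(\cS)^{1/t}$.

It remains to treat $\xi_F$. Let $\widetilde\beta$ be the vector with $\widetilde\beta_J=\beta_J^F$ when $N(J)\in\cR_F$. By \eqref{lattice} and \eqref{sparseE}, $\|\widetilde\beta|_{Y_F}\|^t\lesssim|F|_\sigma$ for $F\in\cF$. So \eqref{para}, applied on the tree $\cF$, bounds the contribution of the coordinates of $\xi_F$ with $N(J)\in\cR_F$.

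On $Y_E$, the vector $\xi_F$ vanishes unless $E\in\cE$, and then it equals $\beta^F|_{Y_E}-b_E\in\iota_E\cP$. Put $m_F=\sum_E\|\xi_F|_{Y_E}\|^t$. Cubes of $\cE$ with the same parent in $\cE$ are disjoint, so for $F_1\in\cF$,
\[
\sum_{F\subset F_1}m_F\lesssim\|\beta^{F_1}\|^t+\sum_{E\in\cE,\ E\subset F_1}\|b_E\|^t\lesssim|F_1|_\sigma .
\]
By \eqref{nu} and the Carleson embedding theorem, the remaining contribution is at most
\[
2\Big(\sum_F|c_F-c_{F_0}|^tm_F\Big)^{1/t}\lesssim V(\cS)^{1/t} .\qedhere
\]
\end{proof}

\section{The proof of Theorem \ref{thmS}: Strong-type Inequalities}

\subsection{The Nested Estimate}
We first turn Lemma \ref{tree} into a statement about a truncated kernel. It is used with $t=p$ as stated, and with $t=p'$ after interchanging $(T,\sigma,\cD)$ and $(T^*,\omega,\cD')$. In both cases the $A_p$ condition reads
\begin{equation}\label{At}
\theta_L^t|L|_\omega\le|L|_\sigma,\qquad\theta_L=|L|_\sigma/\ell(L)^d .
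\end{equation}
Let $\cT$ be the tree of all cubes of $\cD$ inside some $Q_0\in\cD$, down to some scale. Let $Y$ be a finite set of cubes $J\Subset Q_0$. For $J\in Y$ suppose that we are given
\begin{itemize}
\item a linear map $D_J$ from bounded functions on $J$ to $L^t(J,\omega)$, such that $\|D_Ju\|_{L^t(\omega)}\lesssim|J|_\omega^{1/t}\osc_Ju$;
\item a function $u_J$ with $|u_J|\le1$, such that $u_J=u_{J'}$ off $L$ whenever $L\in\cT$ and $J,J'\Subset L$.
\end{itemize}
Put $B_L=(D_JT(\chi_Lu_J))_{J\Subset L}$.

\begin{proposition}\label{nested}
If $\|B_L\|^t\lesssim|L|_\sigma$ for all $L\in\cT$, then for any numbers $c_L$,
\[
\Big\|\sum_{L\in\cT\setminus\{Q_0\}}\delta_LB_L\Big\|^t\lesssim V(\cT).
\]
\end{proposition}

\begin{proof}
Restrict $\sigma$ to $Q_0$. Call $L\in\cT$ \emph{heavy} if $|R|_\sigma\le(\ell(R)/\ell(L))^\gamma|L|_\sigma$ for all its ancestors $R\in\cD$, and \emph{light} otherwise. Then $Q_0$ is heavy. Let $L^*$ be the smallest heavy cube containing $L$. Any cube that maximizes $|R|_\sigma\ell(R)^{-\gamma}$ among $R\supset L$ is heavy, so $L^*$ is such a maximizer:
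\begin{equation}\label{heavy}
|R|_\sigma\le\big(\ell(R)/\ell(L^*)\big)^\gamma|L^*|_\sigma\qquad\text{for all }R\in\cD,\ R\supset L .
\end{equation}
If $\ell(L)=2^{-i}\ell(L^*)$, then \eqref{heavy}, \eqref{At} for $L^*$, and \eqref{gamma} give
\begin{equation}\label{light}
\theta_L^t|L|_\omega\le2^{idt-i\gamma(t-1)}|L|_\sigma\le2^{-i}|L|_\sigma .
\end{equation}

We need two elementary estimates. First, let $J\Subset L$, and let $|u|\le1$ be supported in a set $A\subset L^c$. By goodness and $\vartheta(d+1)\le\frac14$,
\begin{equation}\label{out}
\|D_JTu\|_{L^t(\omega)}\lesssim|J|_\omega^{1/t}\big(\ell(J)/\ell(L)\big)^{3/4}|A|_\sigma/\ell(L)^d .
\end{equation}
Second, let $z_R=(z_{R,J})_{J\subset R}$ be vectors with
\begin{equation}\label{decay}
\|z_{R,J}\|_{L^t(\omega)}\lesssim|J|_\omega^{1/t}\big(\ell(J)/\ell(R)\big)^{1/2}\theta_R .
\end{equation}
Then \eqref{lattice} and H\"older's inequality in the depth of $J$ give
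\begin{equation}\label{schur}
\Big\|\sum_Rh_Rz_R\Big\|^t\lesssim\sum_R|h_R|^t\theta_R^t|R|_\omega .
\end{equation}

\emph{Step 1: removing the light cubes.} Let $\delta_L^*$ be the increments of $c_{L^*}$. They vanish on light cubes. Put $h_L=c_L-c_{L^*}$. For $J\in Y$ let $N_J$ be the smallest cube of $\cT$ with $J\Subset N_J$. For $R\supsetneq N_J$ let $R_J$ be the child of $R$ containing $J$, and put $z_{R,J}=D_JT(\chi_{R\setminus R_J}u_J)$. Set $z_{R,J}=0$ otherwise. By \eqref{out} these vectors satisfy \eqref{decay}. Summation by parts gives
\[
\sum_L(\delta_L-\delta_L^*)B_L=\sum_Rh_Rz_R+(h_{N_J}B_{N_J,J})_J .
\]
For heavy $Q$, the cubes $R$ with $R^*=Q$ form a subtree $\cT_Q$, and these subtrees partition $\cT$. By \eqref{schur} and \eqref{light}, the first sum has norm at most $CV(\cT)^{1/t}$.

For the second term fix $Q$ and consider only those $J$ with $N_J\in\cT_Q$. If $L\in\cT_Q$ and $N_J\subset L$, then
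\[
B_{N_J,J}=B_{L,J}-\sum_{R\in\cT_Q,\ R\subset L}z_{R,J}.
\]
By the hypothesis, \eqref{schur} and \eqref{light}, the vector formed by these coordinates has norm at most $C|L|_\sigma^{1/t}$. So \eqref{para} bounds the $t$-th power of the norm of this part of the second term by $CV(\cT_Q)$. We sum over $Q$ using \eqref{lattice}.

It remains to estimate $\sum\delta_L^*B_L$. This is a sum over the tree $\cT^*$ of heavy cubes, in which the increments of $c_L$ are the $\delta_L^*$. The variation on $\cT^*$ is at most $V(\cT)$, because a subtree $\cR$ of $\cT^*$ determines the subtree $\bigcup_{Q\in\cR}\cT_Q$ of $\cT$.

\smallskip
\emph{Step 2: Taylor polynomials.} Let $L$ be heavy and $x\in J\Subset L$. We claim that
\begin{equation}\label{mass}
|B(x,\varrho)|_\sigma\lesssim\big(\varrho/\ell(L)\big)^\gamma\big(\varrho/\ell(J)\big)^{1/4}|L|_\sigma
\end{equation}
for $\varrho\ge\ell(L)$. If $J\Subset L'$ for a child $L'$ of $L$ in $\cT^*$, we claim the same for $\varrho\ge\ell(L')$. Indeed, let $R\in\cD$ contain $J$ and have side between $2$ and $4$ times $\varrho(\varrho/\ell(J))^{\vartheta/(1-\vartheta)}$. Goodness gives $B(x,\varrho)\subset R$. Either $R\supset L$, or $L'\subsetneq R\subset L$ and $R^*=L$. In both cases \eqref{heavy} gives $|R|_\sigma\le(\ell(R)/\ell(L))^\gamma|L|_\sigma$. This is \eqref{mass}, since $\gamma\vartheta/(1-\vartheta)=\frac14$.

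The function $\Phi_L=T(\chi_{(3L)^c}u_J)$ is the same for all $J\Subset L$. Let $S_L$ be its Taylor polynomial of degree $\kappa$ at the center of $L$, with $S_L=0$ if there is no such $J$. Write $\tau=(\ell(L)/\ell(J))^{1/4}$. Since $\gamma+\frac14<d+\kappa+1$, summing \eqref{mass} over annuli bounds the derivatives of $\Phi_L$ of order $\kappa+1$ on $L$ by $C\tau\theta_L\ell(L)^{-\kappa-1}$. Hence
\begin{equation}\label{taylor}
\sup_L|\partial^\alpha(\Phi_L-S_L)|\lesssim\tau\theta_L\ell(L)^{-|\alpha|},\qquad1\le|\alpha|\le\kappa .
\end{equation}
Attach $J$ to the smallest heavy $L$ with $J\Subset L$. Put $\beta=B_{Q_0}$ and $b_L=\beta|_{Y_L}-\iota_LS_L$. Then
\[
B_{L,J}-b_{L,J}=-D_J(\Phi_L-S_L)-D_JT(\chi_{3L\setminus L}u_J).
\]
By \eqref{taylor}, \eqref{out} and \eqref{mass}, the vectors $B_L-b_L$ satisfy \eqref{decay}. So \eqref{schur} and \eqref{At} give \eqref{H1}, and also
\[
\Big\|\sum_L\delta_L^*(B_L-b_L)\Big\|^t\lesssim\sum_L|\delta_L^*|^t|L|_\sigma\le V(\cT).
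\]
Condition \eqref{H2} follows from the bound on $D_J$.

To check \eqref{H3}, let $J\Subset L'$. The difference $S_{L'}-S_L$ is the Taylor polynomial at the center of $L'$ of
\[
T(\chi_{3L\setminus3L'}u_J)+(\Phi_L-S_L).
\]
For $1\le|\alpha|\le\kappa$, \eqref{mass} bounds the derivative $\partial^\alpha$ of the first term at that point by
\[
C\sum_{\ell(L')\le2^j\lesssim\ell(L)}2^{-j(d+|\alpha|)}\big(2^j/\ell(L)\big)^\gamma\tau|L|_\sigma\lesssim\tau\theta_L\ell(L)^{-|\alpha|},
\]
because $\gamma>d+\kappa$. Together with \eqref{taylor} this gives $\ell(L)[S_{L'}-S_L]_L\lesssim\tau\theta_L$, and \eqref{At} yields \eqref{H3}. Lemma \ref{tree} on $\cT^*$ completes the proof.
\end{proof}

\subsection{The Initial Construction}
By duality we may assume that $p\ge2$. Let $\mathfrak N<\infty$ be the norm of $T$, and let $f,g$ be bounded and supported in a cube $Q$. By testing on $Q$ we may subtract their averages over $Q$. Almost surely each grid has a cube containing $Q$, and then $f=\sum_{I\in\cD}\Delta_If$ and $g=\sum_{J\in\cD'}\Delta_Jg$. Let $f_{\rm good}$ and $g_{\rm good}$ be the sums over good cubes. By \eqref{bad}, for $r$ large,
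\[
|\langle Tf,g\rangle_\omega|\le\mathbb E|\langle Tf_{\rm good},g_{\rm good}\rangle_\omega|+\tfrac1{10}\mathfrak N\|f\|_p\|g\|_{p'} .
\]
Subtracting the averages at most doubles each norm, so the last term can be absorbed. It suffices to bound the expectation by $C\|f\|_p\|g\|_{p'}$. By continuity we may also discard all martingale differences below some scale. We write $f,g$ for the resulting finite good sums.

If $p>2$ we use Davis's decomposition \cite{Dav} of $g$. Let $E_j$ denote averaging over the cubes of $\cD'$ of side $2^j$. Put
\[
d_j=\sum_{\ell(J)=2^j}\Delta_Jg,\qquad d_j^*=\sup_{i>j}|d_i|,\qquad z_j=d_j\chi_{\{|d_j|>2d_j^*\}},
\]
and let $g^2=\sum_j(z_j-E_jz_j)$ and $g^1=g-g^2$. Both functions have martingale differences only at good cubes. Since $\sum|z_j|\le2\sup|d_j|$, the dual form of Doob's inequality gives
\begin{equation}\label{davis}
\Big\|\sum_J|\Delta_Jg^2|\Big\|_{p'}\lesssim\|g\|_{p'} .
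\end{equation}
If $\ell(J)=2^j$, then $|\Delta_Jg^1|\le4d_j^*$, and $d_j^*$ is constant on $J$. So $w=4\sup|d_j|+\sup|E_jg^1|$ satisfies $\|w\|_{p'}\lesssim\|g\|_{p'}$ and
\begin{equation}\label{predict}
|\langle g^1\rangle_L|\le\langle w\rangle_J\qquad\text{for every child }L\text{ of }J .
\end{equation}
Adding a small constant on the top cube, we may assume that $w>0$ there. If $p=2$ we simply take $g^1=0$ and $g^2=g$.

We estimate $\langle Tf,g^1\rangle_\omega$ and $\langle Tf,g^2\rangle_\omega$ separately. In each case we write $g^i$ as a sum of \emph{blocks} $g_G=P_Gg^i$. Here $G$ is a good cube, $P_G=\sum_{J\in\mathcal C_G}\Delta_J$, and the $\mathcal C_G$ are disjoint families of good subcubes of $G$. Each block is a sum of \emph{pieces} $\phi_A$, supported in cubes $A\in\cD'$.

\smallskip
\emph{Blocks of $g^2$.} Every good $G$ gives a block $g_G=\Delta_Gg^2$. Its pieces are its restrictions to the children $A$ of $G$, which are multiples of $\chi_A$. Put $a_A=\|\phi_A\|_{p'}$.

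\smallskip
\emph{Blocks of $g^1$.} We select \emph{principal cubes} among the good subcubes of the top cube that have positive measure, at the scales in use. The maximal ones are principal. If $G$ is principal, so are the maximal such $G'\subset G$ with $\langle w\rangle_{G'}>2\langle w\rangle_G$. These $G'$ carry at most half of $|G|_\omega$. Hence $\sum_G\langle w\rangle_G^{p'}|G|_\omega\lesssim\|g\|_{p'}^{p'}$. Let $\mathcal C_G$ consist of the good cubes whose smallest principal ancestor is $G$, and put
\[
\psi_G=\chi_G\sum_{G'\supset G}g_{G'} .
\]
Each value of $\psi_G$ is the average of $g^1$ over a child of a cube in $\mathcal C_G$. So $|\psi_G|\le2\langle w\rangle_G$ by \eqref{predict}, and $|g_G|\le4\langle w\rangle_G$. Each block is a single piece, with $A=G$ and $a_A=4\langle w\rangle_G|G|_\omega^{1/p'}$.

\smallskip
In both cases
\begin{equation}\label{pieces}
\|\phi_A\|_{L^{p'}(\omega)}+\|\chi_AT^*\phi_A\|_{L^{p'}(\sigma)}\lesssim a_A,\qquad\sum_Aa_A^{p'}\lesssim\|g\|_{p'}^{p'} .
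\end{equation}
For $g^2$ this uses only $\fT_*^\circ$, and \eqref{davis} when $p>2$. We split the terms $\langle T\Delta_If,\phi_A\rangle_\omega$, where $\phi_A$ is a piece of $g_G$, into three ranges:
\[
\ell(I)>2^r\ell(G),\qquad2^{-r}\ell(A)<\ell(I)\le2^r\ell(G),\qquad\ell(I)\le2^{-r}\ell(A).
\]

\subsection{The Analysis of Large Cubes}
Write $f=\sum_L\delta_L\chi_L$, where $\delta_L$ are the increments of $c_L=\langle f\rangle_L$. The first range is
\[
\sum_G\sum_{\ell(L)\ge2^r\ell(G)}\delta_L\langle T\chi_L,g_G\rangle_\omega .
\]
By \eqref{cotype}, $\sum|\delta_L|^p|L|_\sigma\lesssim\|f\|_p^p$. So Lemma \ref{sep} controls the terms with $G\cap L=\emptyset$. By \eqref{pieces}, the others sum to at most
\[
C\|g\|_{p'}\Big(\sum_G\Big\|P_G\sum_{L\Supset G}\delta_LT\chi_L\Big\|_{L^p(\omega)}^p\Big)^{1/p}.
\]
Apply Proposition \ref{nested} with $t=p$, $D_G=P_G$ and $u_G=1$. Its hypothesis holds because, by \eqref{cotype} and the bound on $\fT^\circ$,
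\[
\sum_{G\Subset L}\|P_GT\chi_L\|_{L^p(\omega)}^p\lesssim\int_L|T\chi_L|^pd\omega\le|L|_\sigma .
\]
By \eqref{Vmart}, the first range is at most $C\|f\|_p\|g\|_{p'}$.

\subsection{The Analysis of Comparable Cubes}
Let $f_k=\sum_{\ell(I)=2^k}\Delta_If$, so that $\sum_k\|f_k\|_p^p\lesssim\|f\|_p^p$. There are boundedly many ratios $\ell(A)/\ell(I)$ in the second range. Fix one, say $2^m$, and let $\phi^k=\sum_{\ell(A)=2^{k+m}}|\phi_A|$.

The terms $\langle f_k,\chi_AT^*\phi_A\rangle_\sigma$ are controlled by \eqref{pieces} and H\"older's inequality. In $\langle f_k,\chi_{A^c}T^*\phi_A\rangle_\sigma$ we use the cancellation of $\Delta_If$ when $\dist(I,A)\ge\ell(I)$, and the size of $K$ otherwise. The total is at most a multiple of
\[
\sum_k\Big(\sum_{i\ge0}2^{-i}\langle\mathsf A_{2^{k+i}}f_k,\phi^k\rangle_\omega+\sum_{i\le C}\langle\mathsf A_{2^{k+i}}(\chi_{X_{k,i}}f_k),\phi^k\rangle_\omega\Big).
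\]
Here $X_{k,i}$ is the set of points within $2^{k+i}$ of the boundary of a cube of $\cD'$ of side $2^{k+m}$.

The first sum is controlled by \eqref{single}. For the second, a fixed point lies in $X_{k,i}$ with probability at most $C2^i$. Moreover $|f_k|$ is dominated by the corresponding martingale difference of the original function, which does not depend on $\cD'$. Thus
\[
\mathbb E\sum_k\|\chi_{X_{k,i}}f_k\|_p^p\lesssim2^i\|f\|_p^p .
\]
By \eqref{single} and \eqref{pieces}, the second range has expectation at most $C\|f\|_p\|g\|_{p'}$.

\subsection{The Analysis of Small Cubes}
In the third range Lemma \ref{sep} for $T^*$ controls the terms with $I\cap A=\emptyset$. By Burkholder's inequality for $f$, it remains to show that
\begin{equation}\label{last}
\Big\|\Big(\sum_I\Big|\Delta_I\sum_{A\Supset I}T^*\phi_A\Big|^2\Big)^{1/2}\Big\|_{L^{p'}(\sigma)}\lesssim\|g\|_{p'} .
\end{equation}
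We apply Proposition \ref{nested} to $T^*$, with $t=p'\le2$ and $D_I=\Delta_I$. The root $Q_0\in\cD'$ is taken strictly larger than all the cubes $A$.

For $g^2$ take $u_I=1$ and $c_L=\langle g^2\rangle_L$. The hypothesis on $B_L$ follows from Burkholder's inequality and the bound on $\fT_*^\circ$. The variation is at most $C\|g\|_{p'}^{p'}$, by \eqref{VBV} and \eqref{davis} if $p>2$, and by \eqref{Vmart} if $p=2$. This proves \eqref{last} for $g^2$, and completes the case $p=2$.

For $g^1$ put $c_L=2\langle w\rangle_G$, where $G$ is the smallest principal cube containing $L$, and put $c_L=0$ if there is none. These numbers increase as $L$ decreases, and are dominated by twice the dyadic maximal function of $w$. So \eqref{VBV} bounds their variation by $C\|g\|_{p'}^{p'}$. With $\widetilde G$ the principal parent of $G$, define
\[
v_G=\frac{\psi_G}{c_G}-\chi_G\frac{\psi_{\widetilde G}}{c_{\widetilde G}},\qquad u_I=\sum_{G\Supset I}v_G,
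\]
omitting the second term of $v_G$ when $G$ is maximal.

Let $G_1\supset\dots\supset G_m$ be the principal cubes with $I\Subset G_j$, and let $G_{m+1}=\emptyset$. On $G_j\setminus G_{j+1}$ we have $u_I=\psi_{G_j}/c_{G_j}$. Hence $|u_I|\le1$, and
\[
\sum_{L\Supset I}\delta_L\chi_Lu_I=\sum_{G\Supset I}g_G ,
\]
since both sides equal $\psi_{G_j}$ on $G_j\setminus G_{j+1}$ and vanish off $G_1$. If $I\Subset L$, then $u_I$ agrees off $L$ with $v^L=\sum_{G\supset L}v_G$, which does not depend on $I$. Moreover
\[
B_L=\big(\Delta_IT^*(\chi_Lv^L)\big)_{I\Subset L}+\sum_{G\subsetneq L}\big(\Delta_IT^*v_G\big)_{I\Subset G}.
\]
We have $|v^L|\le1$ and $|v_G|\le2$. The $j$-th generation of principal cubes inside $L$ consists of disjoint cubes of total measure at most $2^{1-j}|L|_\omega$. So Burkholder's inequality and \eqref{dual} give
\[
\|B_L\|\lesssim|L|_\omega^{1/p'}+\sum_{j\ge1}\big(2^{-j}|L|_\omega\big)^{1/p'}\lesssim|L|_\omega^{1/p'} .
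\]
Proposition \ref{nested} now gives \eqref{last}. This proves \eqref{main}. The last assertion of Theorem \ref{thmS} follows, since the two weak type norms dominate $\fT_*$ and $\fT$.

\section{The proof of Theorem \ref{thmM} on Maximal Singular Integrals}

\subsection{Sufficiency of the Conditions}
The hypotheses imply those of Theorem \ref{thmS}. So $T$ is bounded, $\fT_*\lesssim1$ for every $p$, and $T_\flat$ is of weak type by Theorem \ref{thmW}.

Let $K$ now be the kernel of $T_{\varepsilon_0/2,R_1}$, and let $\varepsilon(x)\in[\varepsilon_0,R_1)$ be a Borel function. It suffices to bound the linear operator $f\mapsto T_{\varepsilon(x)}f(x)$ uniformly in these choices. On $\R^{n+1}$ define
\[
\widetilde K\big((x,u),(y,v)\big)=K(x,y)\,\zeta\Big(\frac{|x-y|}{|u-v|}\Big).
\]
The last factor is smooth and homogeneous of degree zero in $(x-y,u-v)\ne0$, and on its support $|u-v|\le2|x-y|$. Hence $\widetilde K$ is a truncated smooth kernel of order $d$, with uniform constants.

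Let $\widetilde\sigma$ and $\widetilde\omega$ be the images of $\sigma$ and $\omega$ under $y\mapsto(y,0)$ and $x\mapsto(x,\varepsilon(x))$. The operator $\widetilde T:L^p(\widetilde\sigma)\to L^p(\widetilde\omega)$ is then exactly the linear operator above. Consider a cube $Q\times I\subset\R^{n+1}$. Its $\widetilde\omega$-measure is at most $|Q|_\omega$, and $\widetilde\sigma$ restricted to it is either zero or a copy of $\chi_Q\sigma$. So the $A_p$ constant of the new pair is at most $\fA$, and the forward testing constants of $\widetilde T$ are at most $\fT_\flat$ and $\fT_\flat^\circ$. Since $|\widetilde Tf|\le T_\flat f$, the operator $\widetilde T$ is of weak type, which bounds its dual testing constant. Theorem \ref{thmS} in $\R^{n+1}$ proves part (1).

\subsection{Necessity of the $A_p$ Condition}
The argument is a variant of one in \cite{LSU}. Let $\mathfrak W$ be the weak type norm of $T$, and let $C_3$ be large. Let $I,I'$ be cubes of equal side with $C_3\ell(I)\le\dist(I,I')\lesssim\ell(I)$. By ellipticity and \eqref{kernel}, the values of $K$ on $I'\times I$ differ from a fixed one by at most half its length. So $|T(\chi_I\sigma)|\gtrsim\ell(I)^{-d}|I|_\sigma$ on $I'$ for a suitable truncation, and
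\[
\ell(I)^{-d}|I|_\sigma|I'|_\omega^{1/p}\lesssim\mathfrak W|I|_\sigma^{1/p}.
\]
Given $Q$, decompose $Q\times Q$ minus the diagonal into Whitney products $I'\times I$ of this kind. Each dyadic subcube of $Q$ occurs in boundedly many of them. Since $\sigma(\{x\})=0$ for $\omega$-almost every $x$,
\[
\ell(Q)^{-d}|Q|_\sigma\chi_Q=\sum_{m\ge0}2^{-md}\sum_{\ell(I)=2^{-m}\ell(Q)}\ell(I)^{-d}|I|_\sigma\chi_{I'}\qquad\omega\text{-a.e.}
\]
Each inner sum has $L^p(\omega)$ norm at most $C\mathfrak W|Q|_\sigma^{1/p}$. Hence $\fA\lesssim\mathfrak W$, which proves part (2).

\subsection{An Example for $p<2$}
The measures are of the type introduced in \cite{LSU3} and used for $p\ne2$ in \cite{ALSU}. Let $\sigma$ be the middle-thirds Cantor measure. Each of the $2^k$ Cantor intervals $I$ of generation $k$ has length $3^{-k}$, mass $2^{-k}$, and a center $z_I$. Put $\theta_k=(3/2)^k$ and let $\omega$ have mass $2^{-k}\theta_k^{-p}$ at each $z_I$.

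An interval $Q$ of length comparable to $3^{-k}$ that meets the Cantor set contains only points $z_I$ of generation at least $k-C$. So $|Q|_\sigma\lesssim2^{-k}$ and $|Q|_\omega\lesssim2^{-k}\theta_k^{-p}$. Both measures are finite, and therefore $\fA<\infty$ with $d=1$.

Choose a smooth $\varphi$ supported in $|u|<\frac1{24}$ with $\varphi(0)=1$. Choose a smooth odd $\psi$, with $|\psi|\le1$, supported in $\frac1{12}<|u|<\frac7{12}$ and equal to $1$ on $[\frac16,\frac12]$. Define
\[
K(x,y)=\sum_I3^k\varphi\big(3^k(x-z_I)\big)\psi\big(3^k(y-z_I)\big).
\]
The terms have disjoint supports in $x$, and $|x-y|\approx3^{-k}$ on the support of each. So \eqref{kernel} holds. We have $T_\flat f(z_I)\le3^k\int_I|f|\,d\sigma\lesssim M_pf(z_I)$ by \eqref{Mp}, so $T_\flat$ is of weak type.

If $I\subset Q$, then $T_\flat\chi_Q(z_I)=0$ by symmetry. In each generation at most two other intervals $I$ meet $Q$. Hence
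\[
\int(T_\flat\chi_Q)^p\,d\omega\le2\sum_k2^{-k}\min\big(1,2^k|Q|_\sigma\big)^p\lesssim|Q|_\sigma,
\]
and $\fT_\flat^\circ<\infty$.

Finally, let $r_k$ equal $-1$ on the left child and $1$ on the right child of each interval of generation $k$. These functions are orthonormal in $L^2(\sigma)$. So $f=\sum_{k<m}r_k$ has $\|f\|_{L^p(\sigma)}\le m^{1/2}$, while $Tf(z_I)=\theta_k$ for $k<m$ and a suitable truncation. Thus $\|Tf\|_{L^p(\omega)}\ge m^{1/p}$, and $T$ is unbounded when $p<2$. This proves part (3).

\end{document}
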